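\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\ov}{\overline}
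\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\sss}{\subsubsection}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{char}

\title{Counterexamples to Kac's cell conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kac conjectured that the isomorphism classes of indecomposable representations of a quiver with a given dimension vector can be decomposed into affine spaces. We show that this is false, whether the cells are taken to be subvarieties of the orbit space or algebraic families of representations. In characteristic zero the conjecture fails in both senses for every divisible root of negative norm. In the first sense it also fails for some indivisible Schur roots, in every characteristic. In characteristic zero we also determine exactly which roots admit an algebraic normal form, and we construct absolutely indecomposable representations over arbitrary central division algebras.
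\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The cell problem}
Let $Q$ be a finite quiver with vertex set $I$, possibly with loops, and let $k$ be an algebraically closed field. For a dimension vector $\alpha$, let $R_\alpha$ be the vector space of representations of $Q$ on the spaces $k^{\alpha_i}$. The group $G_\alpha=\prod_{i\in I}\GL_{\alpha_i}$ acts on $R_\alpha$, and the indecomposable representations form a constructible $G_\alpha$-stable subset
\begin{equation*}
\Ind_\alpha\subset R_\alpha .
\end{equation*}
Kac \cite{Kac80,Kac82,Kac83} proved that $\Ind_\alpha$ is non-empty exactly when $\alpha$ is a positive root. He also proved that the isomorphism classes of absolutely indecomposable representations of dimension $\alpha$ over $\bF_q$ are counted by a polynomial $A_\alpha(q)\in\bZ[q]$.

Kac conjectured that the coefficients of $A_\alpha(q)$ are non-negative, and in \cite[Conjecture 9]{Kac83} he proposed a geometric reason. The set $\Ind_\alpha/G_\alpha$ should be a disjoint union of locally closed subvarieties isomorphic to affine spaces, and the coefficient of $q^m$ should count those of dimension $m$. We call this the \emph{cell conjecture}.

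Since $\Ind_\alpha/G_\alpha$ is not a variety, one has to say what a cell is. There are two natural choices.

\begin{defn}\label{d:cell}
Let $Z\subset \Ind_\alpha$ be a $G_\alpha$-stable subset.
\begin{enumerate}
\item $Z$ is a \emph{quotient cell} if it is locally closed in $R_\alpha$ and, with its reduced structure, has a geometric quotient isomorphic to some $\bA^m$.
\item $Z$ is a \emph{family cell} if there is a morphism $\bA^m\to R_\alpha$ which induces a bijection from $\bA^m(k)$ onto the set of orbits in $Z$.
\end{enumerate}
\end{defn}

A quotient cell is a locally closed subvariety of the orbit space, where the orbit space carries the quotient topology and the sheaf of invariant functions. A family cell is a normal form whose matrix entries are polynomials in free parameters.

The non-negativity of the coefficients is now a theorem. It is due to Crawley-Boevey and Van den Bergh \cite{CBVdB} for indivisible $\alpha$, and to Hausel, Letellier and Rodriguez-Villegas \cite{HLRV} in general. Both proofs are cohomological and do not produce cells. Kinser and Weist \cite{KW} approach the cell conjecture through family cells which are affine subspaces of $R_\alpha$, and they construct such decompositions for certain roots. The cell conjecture has also attracted attention because it would imply that fields of matrix invariants are rational; see \cite{LB} for that problem.

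In this paper we disprove the cell conjecture for both kinds of cells.

\subsection{The main results}
Let $\form{-,-}$ be the Euler form of $Q$, and let $\gcd(\alpha)$ be the greatest common divisor of the $\alpha_i$.

\begin{theorem}\label{th:main}
Suppose $\ch(k)=0$. Let $\alpha$ be a positive root with $\form{\alpha,\alpha}<0$ and $n=\gcd(\alpha)>1$.
\begin{enumerate}
\item $\Ind_\alpha$ is not a finite union of subsets each of which is a quotient cell or a family cell.
\item If $n$ is not square-free, this remains true when all varieties $\Gm^a\times\bA^b$ are allowed in place of $\bA^m$ in Definition \ref{d:cell}.
\end{enumerate}
\end{theorem}

Here the cells are not required to be disjoint, and their number is arbitrary.

\begin{exam}
The smallest case is the quiver with one vertex and two loops, with $\alpha=2$. This is the classification of pairs of $2\times 2$ matrices up to conjugation. We have $A_\alpha(q)=q^5+q^3$, but there is no decomposition into cells. An example without oriented cycles is the Kronecker quiver with three arrows and $\alpha=(2,2)$.
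\end{exam}

For quotient cells there is a second obstruction, which has nothing to do with divisibility. Let $Q_m$ be the quiver with vertices $1,2,3$, with $m$ arrows from $1$ to $2$ and $m$ arrows from $2$ to $3$. Recall that a \emph{brick} is a representation whose only endomorphisms are scalars, and a \emph{Schur root} is the dimension vector of a brick.

\begin{theorem}\label{th:indiv}
Let $k$ have any characteristic and let $m\ge 3$. For the root $\alpha=(1,4,1)$ of $Q_m$, the set $\Ind_\alpha$ is not a finite disjoint union of quotient cells. This root is a Schur root if $m\geq 4$.
\end{theorem}

\begin{remark}
Two weaker forms of the cell conjecture are not decided here. The first asks for a decomposition into family cells when $\alpha$ is indivisible. The second asks only for a piecewise algebraic bijection between $\Ind_\alpha/G_\alpha$ and a disjoint union of affine spaces. In the second form each affine space may be cut into pieces, so it need not be a subvariety or carry a family.
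\end{remark}

\subsection{Other results}
The proof of Theorem \ref{th:main} excludes normal forms over any parameter variety. In fact we can say exactly when such normal forms exist.

\begin{theorem}\label{th:normal}
Suppose $\ch(k)=0$. For a positive root $\alpha$, the following are equivalent.
\begin{enumerate}
\item Either $\gcd(\alpha)=1$ or $\form{\alpha,\alpha}=0$.
\item There is a constructible subset of $\Ind_\alpha$ which meets every orbit in $\Ind_\alpha$ exactly once.
\item For every field $K\supset k$, an indecomposable representation of dimension $\alpha$ over $\ov K$ which is isomorphic to all its Galois conjugates can be defined over $K$.
\end{enumerate}
\end{theorem}

Theorems \ref{th:main} and \ref{th:normal} rest on an existence theorem over division algebras. Let $D$ be a central division algebra of degree $n$ over a field $K$. A representation of $Q$ by matrices over $D$, of dimension $\beta$, gives a representation over $\ov K$ of dimension $n\beta$ through an isomorphism $D\otimes_K\ov K\cong\Mat_n(\ov K)$. We call the former \emph{absolutely indecomposable} if the latter is indecomposable.

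\begin{theorem}\label{th:div}
Let $K$ be a field of characteristic zero and let $D$ be a central division algebra of degree $n$ over $K$. Let $\alpha$ be a positive root with $\form{\alpha,\alpha}<0$ and $n\mid\gcd(\alpha)$. Then $Q$ has an absolutely indecomposable representation over $D$ of dimension $\alpha/n$.
\end{theorem}

\begin{remark}
For Schur roots, the link between quiver moduli and division algebras is well known. Schofield \cite{Sch} relates these moduli spaces birationally to matrix invariants. Reineke and Schr\"oer \cite{RS} study the Brauer class which obstructs a universal family of stable representations. Hoskins and Schaffhauser \cite{HS} describe rational points of the moduli spaces by representations over division algebras.

For a Schur root, Theorem \ref{th:div} is immediate because bricks form an open set. The assertion of Theorem \ref{th:main} about family cells is then a form of this known obstruction. We add the treatment of quotient cells, the case of roots which are not Schur, and the indivisible examples.
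\end{remark}

\subsection{Sketch of proof of the main result}

\sss{General strategy}
Take an absolutely indecomposable representation over a non-commutative division algebra $D$ with center $K\supset k$. Its isomorphism class over $\ov K$ is Galois invariant. If it lies in a cell, it therefore defines a $K$-point of that cell.

In a family cell, this $K$-point gives a model of the representation over $K$, and such a model forces $D=K$. A quotient cell need not carry a family a priori, but it does carry a Brauer class, whose value at our $K$-point is $\pm[D]$. The Brauer group of affine space vanishes, so again $D=K$.

\sss{Roots which are not Schur}
It remains to prove Theorem \ref{th:div}. When $\alpha$ is not a Schur root, a general point of $R_\alpha$ is decomposable. We work instead with a fiber of the moment map for the double quiver, with a parameter $\lambda$ which is generic subject to $\lambda\cdot\alpha=0$, as in \cite{CB,CBVdB}. Reflection functors carry a generic point of such a fiber, with its $D$-structure, from the fundamental region to $\alpha$. A trace argument shows that the summands of the underlying representation of $Q$ have dimension vectors proportional to $\alpha$. A count of parameters then shows that there is only one summand.

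\subsection{Convention}

\sss{Roots}
For an arrow $a$ we write $s(a)$ and $t(a)$ for its source and target. We put
\begin{equation*}
\form{\alpha,\beta}=\sum_{i\in I}\alpha_i\beta_i-\sum_a\alpha_{s(a)}\beta_{t(a)},\qquad p(\alpha)=1-\form{\alpha,\alpha}.
\end{equation*}
Thus $\form{\alpha,\alpha}=\dim G_\alpha-\dim R_\alpha$. Let $(\alpha,\beta)=\form{\alpha,\beta}+\form{\beta,\alpha}$, and let $e_i$ be the standard basis of $\bZ^I$. A vertex $i$ without loops gives the reflection $s_i(\alpha)=\alpha-(\alpha,e_i)e_i$, which preserves $\form{\alpha,\alpha}$ and $\gcd(\alpha)$.

The \emph{fundamental region} consists of the nonzero dimension vectors $\alpha$ with connected support such that $(\alpha,e_i)\le 0$ for all $i$. A positive root $\alpha$ either has $\form{\alpha,\alpha}=1$, or is obtained by reflections from the fundamental region and has $\form{\alpha,\alpha}\le 0$.

We use two further results of Kac \cite{Kac80,Kac82,Kac83}; see also \cite{KR}.

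\begin{fact}\label{f:Kac}
Over any algebraically closed field, the following hold.
\begin{enumerate}
\item If a $G_\alpha$-stable locally closed subvariety of $R_\alpha$ is contained in $\Ind_\alpha$ and has a geometric quotient $B$, then $\dim B\le p(\alpha)$.
\item If $\alpha$ lies in the fundamental region and $\form{\alpha,\alpha}<0$, then the bricks form a non-empty open subset of $R_\alpha$.
\end{enumerate}
\end{fact}

\sss{Quotients}
Varieties are reduced and separated. A geometric quotient $\pi:Z\to B$ is an open surjective morphism whose fibers are the orbits and for which $\cO_B$ is the sheaf of invariant functions. Every invariant morphism out of $Z$ factors through $\pi$. By Rosenlicht's theorem \cite{Ros}, a variety with an action of an algebraic group has a dense open stable subset with a geometric quotient.

\sss{The character $\epsilon$}\label{sss:eps}
Let $x$ be an indecomposable representation over an algebraically closed field. Then $\End(x)$ is local, so every $u\in\End(x)$ has a single eigenvalue $\epsilon(u)$. The map $\epsilon$ is an algebra homomorphism. In characteristic zero we have $\epsilon(u)=\tr(u)/\sum_i\alpha_i$.

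The group $\Aut(x)$ is the product of the scalars and the unipotent group $1+\ker\epsilon$. Hence $\epsilon$ is its only character which restricts to the identity on the scalars.

\section{An indivisible counterexample}\label{s:indiv}

In this section $k$ has arbitrary characteristic. We show that quotient cells respect the stratification by the dimension of the endomorphism algebra. We then exhibit a stratum which cannot be a disjoint union of cells.

\subsection{Endomorphisms along a quotient}

\begin{lemma}\label{l:const}
Let $Z\subset R_\alpha$ be a $G_\alpha$-stable locally closed subvariety with a geometric quotient $\pi:Z\to B$, where $B$ is irreducible. Then $Z$ is irreducible and $\dim\End(x)$ is constant on $Z$.
\end{lemma}

\begin{proof}
The map $\pi$ is open and surjective with irreducible base and irreducible fibers, so $Z$ is irreducible. Put $d=\dim Z-\dim B$. A general fiber has dimension $d$, and every fiber has dimension at least $d$. Orbit dimension is lower semicontinuous, so every orbit has dimension at most $d$. Hence all orbits have dimension $d$, and $\dim\End(x)=\dim G_\alpha-d$.
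\end{proof}

\subsection{The root $(1,4,1)$}
Let $Q=Q_m$ with $m\ge3$, let $\alpha=(1,4,1)$ and put $V=k^4$. A point of $R_\alpha$ is a pair of linear maps
\begin{equation*}
k^m\xrightarrow{\ f\ }V\xrightarrow{\ h\ }k^m .
\end{equation*}
An endomorphism of $(f,h)$ is a triple $(a,u,b)\in k\times\End(V)\times k$ with $uf=af$ and $hu=bh$.

\begin{lemma}\label{l:141}
The representation $(f,h)$ is indecomposable if and only if $hf\ne0$ and $\ker h\subset\im f$. In this case
\begin{equation}\label{end141}
\dim\End(f,h)=1+(4-\rk f)(4-\rk h).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $hf=0$, and let $u$ be a projection of $V$ onto $\im f$. Then $(1,u,0)$ is a nontrivial idempotent endomorphism.

Suppose $hf\neq0$. For any endomorphism we have $ahf=huf=bhf$, so $a=b$. Subtracting a scalar, we find
\begin{equation*}
\End(f,h)=k\oplus\Hom(\coker f,\ker h).
\end{equation*}
If $\ker h\subset \im f$, the second summand has square zero, so the algebra is local. Otherwise choose $v\in\ker h$ outside $\im f$, and a linear form $\phi$ on $V$ which kills $\im f$ and has $\phi(v)=1$. Then $(0,v\otimes\phi,0)$ is a nontrivial idempotent.
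\end{proof}

In particular $\alpha$ is a root. For $m\ge4$ we may take $f$ surjective and $h\neq 0$, so $\alpha$ is a Schur root.

\sss{The stratum}
Let $\Sigma\subset\Ind_\alpha$ be the locus where $\dim\End=2$. By \eqref{end141} it is given by $\rk f=\rk h=3$ and $\ker h\subset\im f$. Equivalently,
\begin{equation*}
\Sigma=\{(f,h)\mid \rk f=\rk h=3,\ \rk hf=2\}.
\end{equation*}
Let $P$ be the variety of the following data:
\begin{itemize}
\item subspaces $A\subset A'\subset k^m$ of codimensions $3$ and $2$;
\item subspaces $C'\subset C\subset k^m$ of dimensions $2$ and $3$;
\item an isomorphism $c:k^m/A'\to C'$, up to a nonzero scalar.
\end{itemize}
We have a $G_\alpha$-invariant morphism
\begin{equation*}
\rho:\Sigma\to P,\qquad (f,h)\mapsto(\ker f\subset\ker hf,\ \im hf\subset \im h,\ [hf]).
\end{equation*}

\begin{lemma}\label{l:rho}
The map $\rho$ is surjective, and its fibers are the orbits in $\Sigma$.
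\end{lemma}

\begin{proof}
Fix a point of $P$ and a representative $c$. Using $G_\alpha$, any pair in the fiber can be brought to the following form. We have $V=(k^m/A)\oplus kv$, the map $f$ is the natural one, and $h$ is induced by $c$ on the first summand. The only remaining datum is the vector $h(v)\in C\setminus C'$. Every such vector gives a pair in the fiber.

Replacing $v$ by $av+f(y)$, with $a\in k^\times$ and $y\in k^m$, replaces $h(v)$ by $ah(v)+c(y)$. These substitutions act transitively on $C\setminus C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:indiv}]
Suppose $\Ind_\alpha$ is a finite disjoint union of quotient cells. By Lemma \ref{l:const}, $\Sigma$ is the union of some of them, say $N\geq1$. The restriction of $\rho$ to each of these cells factors through an injective morphism from an affine space to $P$. By Lemma \ref{l:rho}, the images partition $P$.

Let $\chi_c$ be the $\ell$-adic Euler characteristic with compact support, for $\ell\ne\ch(k)$. A bijective morphism of varieties preserves $\chi_c$, because it is finite and radicial over each stratum of a suitable stratification of the target. Hence $\chi_c(P)=N$.

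On the other hand, $P$ is a Zariski locally trivial fibration over a product of two flag varieties, with fiber $\PGL_2=\bP^3\setminus(\bP^1\times\bP^1)$. This fiber has $\chi_c=0$. Therefore $\chi_c(P)=0$, a contradiction.
\end{proof}

\begin{remark}
For $m=3$, the stratum $\Sigma$ contributes $(q^2+q+1)^2(q^3-q)$ to the Kac polynomial. The remaining indecomposables have $(\rk f,\rk h)=(3,2)$ or $(2,3)$, and each type contributes $(q^2+q+1)^2(q+1)$. Thus
\begin{equation*}
A_\alpha(q)=(q^2+q+1)^2(q^3+q+2).
\end{equation*}
The coefficients are non-negative only because of a cancellation between strata.
\end{remark}

\section{Indecomposable representations over division algebras}\label{s:div}

This section proves Theorem \ref{th:div}. Throughout, $K$ is a field of characteristic zero and $D$ is a central division algebra of degree $n$ over $K$.

\subsection{Twisted representations}\label{ss:twisted}
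For a dimension vector $\beta$, consider the $K$-vector space
\begin{equation*}
R^D_\beta=\bigoplus_a\Mat_{\beta_{t(a)}\times\beta_{s(a)}}(D).
\end{equation*}
Fix an isomorphism $\iota:D\otimes_K\ov K\to\Mat_n(\ov K)$. Applying it to each matrix entry identifies $R^D_\beta\otimes_K\ov K$ with $R_{n\beta}(\ov K)$. We write $\ov x$ for the image of $x$. We use the same notation after extending scalars from $K$ to a larger field.

By the Skolem--Noether theorem, there is a locally constant map $\sigma\mapsto g_\sigma$ from $\Gal(\ov K/K)$ to $\GL_n(\ov K)$ such that $\iota\circ(1\otimes\sigma)=\Ad(g_\sigma)\circ\sigma\circ\iota$. Then
\begin{equation}\label{cocycle}
g_\sigma\,\sigma(g_\tau)=c_{\sigma,\tau}\,g_{\sigma\tau},\qquad c_{\sigma,\tau}\in\ov K^\times .
\end{equation}
The cocycle $c$ represents $[D]\in\Br(K)$, up to a sign convention which will not matter; see \cite[Chapter 4]{GS}. Embed $\GL_n$ block diagonally in $G_{n\beta}$. For $x\in R^D_\beta$ we get
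\begin{equation}\label{descent}
g_\sigma\cdot\sigma(\ov x)=\ov x\qquad\text{for all }\sigma\in\Gal(\ov K/K).
\end{equation}

\subsection{Counting parameters}
Let $F\subset\Omega$ be algebraically closed fields. For a representation $X$ of a quiver over $\Omega$, let $\td(X)$ be the least transcendence degree over $F$ of an intermediate field over which $X$ can be defined. It depends only on the isomorphism class of $X$.

\begin{lemma}\label{l:td}
\begin{enumerate}
\item Let a connected algebraic group $H$ act on a variety $Y$, both over $F$, and let $y\in Y(\Omega)$. Then the orbit $H(\Omega)y$ contains a point defined over a field of transcendence degree at most $\dim Y-\dim Hy$ over $F$.
\item If $y$ is an indecomposable representation of $Q$ over $\Omega$ of dimension $\gamma$, then $\td(y)\le p(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y'$ be the smallest closed $H$-stable $F$-subvariety of $Y$ containing $y$. It is irreducible, and $y$ lies in every non-empty $H$-stable open subset of $Y'$. Choose such a subset $U$ with a geometric quotient $U\to B$ and with all orbits of the same dimension.

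By minimality of $Y'$, the point $y$ maps to the generic point of $B$. This gives an embedding $F(B)\subset\Omega$. Let $L$ be the algebraic closure of $F(B)$ in $\Omega$. The fiber of $U\to B$ over the resulting $L$-point of $B$ has an $L$-point, and that point lies in $H(\Omega)y$. The transcendence degree of $L$ is $\dim B=\dim Y'-\dim Hy$.

(2) Apply the same argument to $G_\gamma$ acting on $R_\gamma$. The constructible stable set $Y'\cap\Ind_\gamma$ contains $y$, so it is dense in $Y'$. We may therefore choose $U\subset\Ind_\gamma$. Then $\dim B\le p(\gamma)$ by Fact \ref{f:Kac}(1).
\end{proof}

\subsection{The moment map}
A representation of the double of $Q$ is a pair $(x,\xi)$, where $x\in R_\alpha$ and each $\xi_a$ is a linear map in the direction opposite to $x_a$. Let $\frg_\alpha$ be the Lie algebra of $G_\alpha$, and put
\begin{equation*}
\mu(x,\xi)=\sum_a(x_a\xi_a-\xi_ax_a)\in\frg_\alpha .
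\end{equation*}
We regard $\lambda\in\bQ^I$ as a central element of $\frg_\alpha$. The solutions of $\mu(x,\xi)=\lambda$ are the modules over the deformed preprojective algebra $\Pi^\lambda$ of \cite{CBH}.

The next lemma is Crawley-Boevey's lifting criterion \cite[\S3]{CB}.

\begin{lemma}\label{l:lift}
Let $x\in R_\alpha(\Omega)$. The equation $\mu(x,\xi)=\lambda$ has a solution $\xi$ if and only if $\tr(\lambda u)=0$ for all $u\in\End(x)$. In that case the solutions form an affine space of dimension $\dim\End(x)-\form{\alpha,\alpha}$.
\end{lemma}

\begin{proof}
Under the trace pairings, the linear map $\xi\mapsto\mu(x,\xi)$ is the transpose of the map $\frg_\alpha\to R_\alpha$ given by $u\mapsto(u_{t(a)}x_a-x_au_{s(a)})_a$. The latter has kernel $\End(x)$. So the former has image $\End(x)^\perp$, and its kernel has dimension $\dim R_\alpha-\dim\frg_\alpha+\dim\End(x)$.
\end{proof}

We say that $\lambda\in\bQ^I$ is \emph{generic for $\alpha$} if $\lambda\cdot\alpha=0$, and $\lambda\cdot\gamma\ne0$ for every $0\le\gamma\le\alpha$ which is not proportional to $\alpha$. The following is a version of the dimension count in \cite[\S4]{CB}.

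\begin{prop}\label{p:indec}
Suppose $\ch(\Omega)=0$, $\form{\alpha,\alpha}<0$ and $\lambda$ is generic for $\alpha$. Let $X=(x,\xi)$ be a $\Pi^\lambda$-module over $\Omega$ of dimension $\alpha$ such that $\End(X)=\Omega$ and $\td(X)\ge 2p(\alpha)$. Then $x$ is indecomposable.
\end{prop}

\begin{proof}
Write $x=x_1\oplus\cdots\oplus x_r$ with $x_j$ indecomposable of dimension $\gamma_j$. Apply Lemma \ref{l:lift} to the projection onto $x_j$ to get $\lambda\cdot\gamma_j=0$. Hence $\gamma_j=m_j\delta$, where $\delta=\alpha/\gcd(\alpha)$ and the $m_j$ are positive integers.

By Lemma \ref{l:td}(2), we may replace $X$ by an isomorphic module so that $x$ is defined over an algebraically closed subfield $L\subset\Omega$ of transcendence degree at most $\sum_jp(\gamma_j)$ over $F$. Let $Y$ be the $L$-variety of solutions $\eta$ of $\mu(x,\eta)=\lambda$. The connected group $\Aut(x)$ acts on $Y$. The stabilizer of $\xi\in Y(\Omega)$ consists of scalars, so the orbit of $\xi$ has dimension $\dim\End(x)-1$.

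By Lemmas \ref{l:td}(1) and \ref{l:lift}, this orbit contains a point defined over a field whose transcendence degree over $L$ is at most
\begin{equation*}
\dim\End(x)-\form{\alpha,\alpha}-(\dim\End(x)-1)=p(\alpha).
\end{equation*}
Therefore $\td(X)\le p(\alpha)+\sum_jp(\gamma_j)$. Our hypothesis now gives $p(\alpha)\le\sum_jp(\gamma_j)$.

Put $d=-\form{\delta,\delta}\ge1$. Then
\begin{equation*}
p(\alpha)-\sum_jp(\gamma_j)=1-r+d\sum_{j\ne l}m_jm_l\ \ge\ 1-r+r(r-1)=(r-1)^2 .
\end{equation*}
It follows that $r=1$.
\end{proof}

\sss{Reflection functors}\label{sss:refl}
Let $i$ be a vertex without loops, and suppose $\lambda_i\ne0$. Define $\lambda'$ by $\lambda'\cdot\gamma=\lambda\cdot s_i(\gamma)$. By \cite[Theorem 5.1]{CBH}, there is a linear equivalence from $\Pi^\lambda$-modules to $\Pi^{\lambda'}$-modules which acts by $s_i$ on dimension vectors. Its inverse is the corresponding functor for $\lambda'$.

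We recall its form. Let $X_\oplus$ be the direct sum of the spaces at the sources of all arrows of the double ending at $i$. The relation at $i$ provides maps $X_i\to X_\oplus\to X_i$ with composite $\lambda_i$. The functor replaces $X_i$ by the kernel of the second map. The new maps at $i$ are obtained from the inclusion of this kernel and the projection onto it, using rational scalars.

The same construction applies to representations over any division ring containing $\bQ$. It commutes with extension of scalars and with the passage from $X$ to $\ov X$. Since the inverse functor has the same form, reflection functors preserve $\td$.

\subsection{Proof of Theorem \ref{th:div}}

\sss{Choice of parameter}
Write $\alpha=s_{i_r}\cdots s_{i_1}(\alpha_0)$ with $\alpha_0$ in the fundamental region. Then $n$ divides $\gcd(\alpha_0)$, and $p(\alpha_0)=p(\alpha)$. We denote this last number by $p$. Put $w_j=s_{i_r}\cdots s_{i_{j+1}}$ for $0\le j\le r$, so that $w_r=1$ and $w_0(\alpha_0)=\alpha$.

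The vectors $w_j(e_{i_j})$, for $1\leq j\leq r$, have norm $1$, so none of them is proportional to $\alpha$. We may therefore choose $\lambda\in\bQ^I$ generic for $\alpha$ and with $\lambda\cdot w_j(e_{i_j})\ne0$ for all these $j$. Indeed, we only have to avoid finitely many proper subspaces of $\alpha^\perp$.

Define $\lambda^{(j)}$ by $\lambda^{(j)}\cdot\gamma=\lambda\cdot w_j(\gamma)$. Then $\lambda^{(0)}\cdot\alpha_0=0$. Moreover, the reflection functor at $i_j$ is defined and takes $\Pi^{\lambda^{(j-1)}}$-modules to $\Pi^{\lambda^{(j)}}$-modules.

\sss{A generic module in the fundamental region}
Let $K_1$ be the function field of the affine space $R^D_{\alpha_0/n}$ over $K$, and let $x_0$ be its tautological $K_1$-point. The matrix entries of $\ov x_0$ are algebraically independent over $\ov K$. By Fact \ref{f:Kac}(2), $\ov x_0$ is a brick.

Consider the equation $\mu(x_0,\xi)=\lambda^{(0)}$ for matrices $\xi$ over $D\otimes_KK_1$. It is an inhomogeneous linear system over $K_1$. By Lemma \ref{l:lift}, its solutions over $\ov K_1$ form an affine space of dimension $p$. The same therefore holds over $K_1$. Let $L$ be the function field of this affine space, let $\xi_0$ be its tautological point, and put $X_0=(x_0,\xi_0)$. The field $L$ is purely transcendental over $K$, so $D\otimes_KL$ is a division algebra.

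Take $\Omega=\ov L$ and $F=\ov K$. We have $\End(\ov X_0)=\Omega$ because $\ov x_0$ is a brick. The entries of $\ov X_0$ generate a field of transcendence degree $\dim R_{\alpha_0}+p$ over $F$. Moving a point by an element of $G_{\alpha_0}(\Omega)$ changes its transcendence degree by at most $\dim G_{\alpha_0}-1$, since scalars act trivially. Hence
\begin{equation*}
\td(\ov X_0)\ \ge\ \dim R_{\alpha_0}+p-\dim G_{\alpha_0}+1=2p .
\end{equation*}

\sss{Reflection and specialization}
Apply the reflection functors at $i_1,\dots,i_r$ to $X_0$. We obtain a $\Pi^\lambda$-module $X=(x,\xi)$ over $D\otimes_KL$ of dimension $\alpha/n$. By \S\ref{sss:refl} we still have $\End(\ov X)=\Omega$ and $\td(\ov X)\ge2p$. Proposition \ref{p:indec} shows that $\ov x$ is indecomposable.

Write $L=K(t_1,\dots,t_N)$. Then $x$ is a rational map $\bA^N_K\dashrightarrow R^D_{\alpha/n}$. Over $\ov K$, it sends the generic point into the constructible set $\Ind_\alpha$. It therefore sends a dense open subset of $\bA^N_{\ov K}$ into $\Ind_\alpha$. Since $K$ is infinite, this open subset contains a point of $K^N$. The value of $x$ at that point is the required representation over $D$. \qed

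\section{The Brauer class of a quotient}\label{s:brauer}

In this section $\ch(k)=0$ and $G=G_\alpha$. Let $Z\subset R_\alpha$ be a $G$-stable locally closed subvariety contained in $\Ind_\alpha$. Assume it has a geometric quotient $\pi:Z\to B$ with $B$ smooth and irreducible. We attach to $\pi$ a Brauer class on all of $B$. The points of $Z$ are not assumed to be bricks.

\subsection{Smoothness of the quotient map}

\begin{lemma}\label{l:smooth}
The morphisms $\pi:Z\to B$ and $G\times Z\to Z\times_BZ$, $(g,x)\mapsto(x,gx)$, are smooth and surjective.
\end{lemma}

\begin{proof}
Let $E$ be the reduced structure of $Z\times_BZ$. It is closed in $Z\times Z$. For $(x,y)\in E$, the space $\Hom(x,y)$ is the kernel of a linear map $\frg_\alpha\to R_\alpha$ which depends algebraically on $(x,y)$. By Lemma \ref{l:const} its dimension is constant. Since $E$ is reduced, these spaces form a vector bundle over $E$.

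The open subset of invertible elements in this bundle is the fiber product of $G\times Z$ and $E$ over $Z\times Z$. This fiber product equals $G\times Z$, because $G\times Z$ is reduced and so maps into $E$. Hence $G\times Z\to E$ is smooth and surjective. It follows that both projections $E\to Z$ are smooth.

In particular $E\times_ZE$ is reduced, so $E$ is an equivalence relation on $Z$ in the scheme-theoretic sense. By Artin's theorem \cite[Corollary 6.3]{Art}, the quotient $Y=Z/E$ is an algebraic space, and $Z\to Y$ is smooth and surjective with $Z\times_YZ=E$. The space $Y$ is integral and of finite type. It is separated because $E$ is closed.

The induced map $Y\to B$ is bijective on $k$-points. It is thus separated and quasi-finite, so $Y$ is a scheme. It is birational because $\ch(k)=0$. Since $B$ is normal, Zariski's main theorem shows that $Y\to B$ is an isomorphism. Both assertions follow.
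\end{proof}

\subsection{Line bundles of weight one}
Let $\cV_i$ be the tautological $G$-equivariant bundle of rank $\alpha_i$ on $Z$. By Lemma \ref{l:const}, the algebras $\End(x)$ form an equivariant bundle of algebras $\cE$ on $Z$. The normalized trace of \S\ref{sss:eps} gives an algebra homomorphism $\epsilon:\cE\to\cO_Z$.

We say that an equivariant bundle has \emph{weight one} if each scalar $t\in\Gm\subset G$ acts on it by multiplication by $t$. For $B'$ \'etale over $B$, let $\cP(B')$ be the groupoid of $G$-equivariant line bundles of weight one on $Z\times_BB'$.

\begin{lemma}\label{l:gerbe}
The stack $\cP$ is a $\Gm$-gerbe on $B$. Its pullback to a field-valued point $b$ of $B$ is the gerbe of equivariant line bundles of weight one on $\pi^{-1}(b)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:smooth}, $\pi$ has sections \'etale locally. Let $s$ be a section over $B'$, and let $H\subset G\times B'$ be its stabilizer. This is the group of units of $s^*\cE$, so it is smooth over $B'$ and hence reduced.

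Again by Lemma \ref{l:smooth}, the orbit map $G\times B'\to Z\times_BB'$ is smooth and surjective, hence an $H$-torsor. So an equivariant line bundle on $Z\times_BB'$ is the same as a line bundle on $B'$ together with a character of $H$. If the bundle has weight one, this character agrees with $\epsilon$ on each geometric fiber by \S\ref{sss:eps}. Since $H$ is reduced, the character equals $\epsilon$.

Therefore $s^*$ is an equivalence from $\cP(B')$ to the groupoid of line bundles on $B'$. This proves the first assertion. The same description holds over a field-valued point and is compatible with pullback, which proves the second.
\end{proof}

Let $\theta_Z\in H^2_{\textup{\'et}}(B,\Gm)$ be the class of $\cP$.

\begin{prop}\label{p:theta}
\begin{enumerate}
\item Let $D$ be a central division algebra of degree $n$ over a field $K\supset k$, with $n\mid\gcd(\alpha)$. Suppose $x\in R^D_{\alpha/n}$ satisfies $\ov x\in Z(\ov K)$. Then $b=\pi(\ov x)$ lies in $B(K)$, and $b^*\theta_Z=\pm[D]$.
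\item The index of the image of $\theta_Z$ in $\Br(k(B))$ divides $\gcd(\alpha)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The point $b$ is Galois invariant by \eqref{descent}. Choose an equivariant line bundle $\cL$ of weight one on $\pi^{-1}(b)_{\ov K}$. Choose also equivariant isomorphisms $\phi_\sigma:\sigma^*\cL\to\cL$, depending in a locally constant way on $\sigma$. Their failure to compose is a scalar $2$-cocycle $z$, which represents $\pm b^*\theta_Z$.

Regard $\phi_\sigma$ as a $\sigma$-semilinear map from the fiber $\cL_{\ov x}$ to the fiber $\cL_{\sigma(\ov x)}$. Follow it by the action of $g_\sigma$. By \eqref{descent}, the result is a $\sigma$-semilinear automorphism $\psi_\sigma$ of the line $\cL_{\ov x}$. Since $\cL$ has weight one, \eqref{cocycle} gives
\begin{equation*}
\psi_\sigma\psi_\tau=z_{\sigma,\tau}\,c_{\sigma,\tau}\,\psi_{\sigma\tau}.
\end{equation*}
Evaluating on a basis vector of $\cL_{\ov x}$ shows that $zc$ is a coboundary.

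(2) Let $\cJ=\ker(\epsilon)\subset\cE$, a nilpotent ideal. After shrinking $B$, the equivariant subsheaves $\cJ^r\cV_i\subset\cV_i$ are subbundles. Let $\cW$ be a nonzero quotient $\cJ^r\cV_i/\cJ^{r+1}\cV_i$. The stabilizers act on $\cW$ through $\epsilon$.

For each local object $\cL$ of $\cP$, the bundle $\cW\otimes\cL^{-1}$ therefore descends to the base. The endomorphism algebras of the descended bundles glue to an Azumaya algebra of degree $\rk\cW$ and class $\pm\theta_Z$. So the index divides $\rk\cW$. Summing over $r$, we see that it divides $\alpha_i$ for every $i$.
\end{proof}

\section{Cells and normal forms}\label{s:cells}

We now prove Theorems \ref{th:main} and \ref{th:normal}. Except in Remark \ref{r:charp}, we assume $\ch(k)=0$.

\subsection{Descent of indecomposable representations}
The two lemmas below are standard, and we include their short proofs. Let $K\supset k$ be a field.

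\begin{lemma}\label{l:no descent}
Let $D$ be a central division algebra over $K$, and let $x\in R^D_\beta$ be absolutely indecomposable. If $\ov x$ is isomorphic to a representation defined over $K$, then $D=K$.
\end{lemma}

\begin{proof}
Write $\ov x=h\cdot y$, where $y$ has entries in $K$. By \eqref{descent}, the element $u_\sigma=h^{-1}g_\sigma\sigma(h)$ is an automorphism of $y$ over $\ov K$. By \eqref{cocycle} we have $u_\sigma\sigma(u_\tau)=c_{\sigma,\tau}u_{\sigma\tau}$. Applying the Galois equivariant homomorphism $\epsilon$ shows that $c$ is a coboundary. Hence $[D]=0$.
\end{proof}

\begin{lemma}\label{l:descent}
Let $M$ be an indecomposable representation over $\ov K$ of dimension $\alpha$ which is isomorphic to all its Galois conjugates. If $\gcd(\alpha)=1$ or $\Br(K)=0$, then $M$ can be defined over $K$.
\end{lemma}

\begin{proof}
Choose a model of $M$ over a finite extension $L$ of $K$, and regard it as a representation over $K$. Its base change to $\ov K$ is a sum of conjugates of $M$, hence is $M^{\oplus[L:K]}$. Let $N$ be an indecomposable summand over $K$. By the Krull--Schmidt theorem, $N\otimes_K\ov K\cong M^{\oplus m}$ for some $m\geq 1$.

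Let $\Delta=\End(N)/\rad$, a division algebra. In characteristic zero the radical commutes with base change, so $\Delta\otimes_K\ov K\cong\Mat_m(\ov K)$. Thus $\Delta$ is central of degree $m$. If $\Br(K)=0$, then $m=1$.

By Wedderburn's principal theorem, $\Delta$ lifts to a subalgebra of $\End(N)$. Each $N_i$ is then a vector space over $\Delta$, so $m^2$ divides $\dim_KN_i=m\alpha_i$. Hence $m$ divides $\gcd(\alpha)$, which settles the other case.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Suppose $\Ind_\alpha$ is a finite union of cells. Let $D$ be a central division algebra of degree $n$ over a field $K\supset k$, to be specified below. By Theorem \ref{th:div}, there is an absolutely indecomposable $x\in R^D_{\alpha/n}$.

The covering of $\Ind_\alpha$ and the injectivity in Definition \ref{d:cell}(2) are assertions about constructible sets, so they remain true over $\ov K$. In particular $\ov x\in Z(\ov K)$ for one of the cells $Z$.

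\sss{Family cells}
Suppose $Z$ is a family cell, given by a morphism $f:B\to R_\alpha$. There is a unique $b\in B(\ov K)$ with $f(b)\cong\ov x$. By \eqref{descent} we have $f(\sigma b)\cong f(b)$ for all $\sigma$, so $b\in B(K)$. Then $f(b)$ is a model of $\ov x$ over $K$. Since $n>1$, this contradicts Lemma \ref{l:no descent}.

This argument applies to any $k$-variety $B$. From now on we may therefore assume that $Z$ is a quotient cell, with quotient $B$.

\sss{Quotient cells}
For part (1), take $K=k(s,t)$, and let $D$ be the symbol algebra $(s,t)_n$, which is a division algebra. Here $B\cong\bA^m$. Since $k$ is algebraically closed of characteristic zero, $H^2_{\textup{\'et}}(\bA^m,\Gm)=0$. Thus $\theta_Z=0$. Proposition \ref{p:theta}(1) gives $[D]=0$, a contradiction.

\sss{Quotient cells with torus factors}
For part (2), let $D$ be the generic division algebra of degree $n$ over $k$, and let $K$ be its center. The class $[D]$ has order $n$. Since $n$ is not square-free, $D$ is not a cyclic algebra; see \cite{Am} and \cite[Chapter 3]{Row}.

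Now $B\cong\Gm^a\times\bA^b$. The group $H^2_{\textup{\'et}}(B,\Gm)$ injects into $\Br(k(B))$, and it is generated by the symbols $(t_i,t_j)_N$ in the coordinates of the torus; see \cite{Mag}. So $\theta_Z$ is described by an integer $N$ and an alternating integer matrix. Put this matrix in normal form by a monomial change of coordinates. Then $\theta_Z$ is the class of a tensor product
\begin{equation}\label{symbols}
(t_1,t_2)_{n_1}\otimes(t_3,t_4)_{n_2}\otimes\cdots\otimes(t_{2r-1},t_{2r})_{n_r},
\qquad n_r\mid\cdots\mid n_2\mid n_1,
\end{equation}
where each symbol algebra is formed with a suitable primitive root of unity.

Over the Laurent polynomial ring, the algebra \eqref{symbols} is a skew Laurent polynomial ring, hence a domain. It therefore becomes a division algebra over $k(B)$. So $\theta_Z$ has index $n_1\cdots n_r$, and its order divides $n_1$.

By Proposition \ref{p:theta}(1), the order of $\theta_Z$ is a multiple of $n$. By Proposition \ref{p:theta}(2), its index divides $n$. Hence $n_1=n$ and $n_j=1$ for $j>1$. Specializing at the point $\pi(\ov x)\in B(K)$, we find that $D$ or its opposite is Brauer equivalent to a symbol algebra of degree $n$. Since $D$ itself has degree $n$, it is cyclic. This contradiction finishes the proof. \qed

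\begin{remark}
The roots covered by Theorem \ref{th:main} need not be Schur roots. For example, take $\alpha=(2,8,2)$ for the quiver $Q_3$ of Section \ref{s:indiv}. Every representation of this dimension has the simple representation at the middle vertex both as a subobject and as a quotient. So none of them is a brick.
\end{remark}

\begin{remark}\label{r:charp}
Suppose $k$ has positive characteristic and $\alpha$ is a Schur root divisible by a prime $\ell\ne\ch(k)$. Then $\Ind_\alpha$ is still not a finite union of family cells. To see this, let $K$ be the perfect closure of $k(s,t)$. The symbol algebra $D=(s,t)_\ell$ remains a division algebra over $K$. Bricks form a non-empty open set and $K$ is infinite, so there is an $x\in R^D_{\alpha/\ell}$ for which $\ov x$ is a brick. Since $K$ is perfect, Lemma \ref{l:no descent} and the argument for family cells apply without change.
\end{remark}

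\subsection{Proof of Theorem \ref{th:normal}}

\sss{$(1)\Rightarrow(2)$}
The set $\Ind_\alpha$ is a finite disjoint union of irreducible $G_\alpha$-stable locally closed subvarieties of $R_\alpha$. By noetherian induction, it is enough to find, in any such subvariety $Z$, a dense open stable subset whose orbits have a constructible set of representatives.

After shrinking $Z$, we may assume it has a geometric quotient $\pi:Z\to B$. Put $K=k(B)$. The geometric generic fiber of $\pi$ is the orbit of an indecomposable representation $M$ over $\ov K$, and this orbit is Galois stable. If $\form{\alpha,\alpha}=0$, then $\dim B\le1$ by Fact \ref{f:Kac}(1), so $\Br(K)=0$ by Tsen's theorem.

In both cases of (1), Lemma \ref{l:descent} shows that $M$ can be defined over $K$. So $\pi$ has a section over a dense open subset of $B$. The image of this section is the required set of representatives.

\sss{$(2)\Rightarrow(3)$}
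Let $S\subset\Ind_\alpha$ be a constructible set of representatives. It remains one over $\ov K$. If the isomorphism class of $M$ is Galois invariant, then its unique representative in $S(\ov K)$ is Galois invariant. That representative has entries in $K$.

\sss{$(3)\Rightarrow(1)$}
Suppose (1) fails, and put $n=\gcd(\alpha)>1$. The integer $\form{\alpha,\alpha}$ is nonzero, at most $1$ and divisible by $n^2$, so it is negative. Let $D=(s,t)_n$ over $K=k(s,t)$. By Theorem \ref{th:div}, there is an absolutely indecomposable $x\in R^D_{\alpha/n}$. The representation $\ov x$ is isomorphic to its Galois conjugates by \eqref{descent}. By Lemma \ref{l:no descent} it cannot be defined over $K$. Hence (3) fails. \qed

\end{document}
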